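\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\av}{\mathrm{av}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{A Trotter--Kato argument for the failure of Fourier's law in harmonic crystals with random masses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a cube of side $N$ in $\mathbb Z^d$, $d\ge2$, we consider the unpinned harmonic crystal with independent random masses. The disorder is fixed and need not be weak. Two opposite free faces are coupled to Langevin baths. We prove that, with probability at least $1-e^{-\sqrt N}$, the stationary heat current per unit area is at least $cN^{-d/(d+1)}$ times the temperature difference. Thus Fourier's law fails, and the lower bound has the order predicted by Chaudhuri, Kundu, Roy, Dhar, Lebowitz, and Spohn. We also prove that the Green--Kubo integral over a time $t$ grows at least like $t^{1/(d+1)}$. Both results are derived from an estimate for the resolvent, the second by means of a Trotter--Kato identity with a corrector, as in Meshkova's work on hyperbolic homogenization.
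\end{abstract}

\section*{Introduction}

This paper concerns heat transport in crystals with isotopic disorder. A perfect harmonic crystal has infinite thermal conductivity. It is an old question whether scattering by random masses alone makes the conductivity finite; see the reviews \cite{BLR,Dh}. In dimension one the problem is well understood. We deal with dimensions $d\ge2$.

\subsection{Problem setting}
Let $\Lambda=\{1,\dots,N\}^d$, $N\ge3$. We identify $\Lambda$ with the torus $(\mathbb Z/N\mathbb Z)^d$. The masses $m_x$, $x\in\Lambda$, are independent and identically distributed in an interval $[m_-,m_+]\subset(0,\infty)$. Their law is otherwise arbitrary; for example, it may be concentrated at two points. Put $\overline m=\E m_x$, and let $M$ be multiplication by $m_x$.

Let $(Lq)(x)=\sum_{|y-x|=1}(q(x)-q(y))$ on the torus. Deleting the bonds that join the faces $\{x_1=N\}$ and $\{x_1=1\}$, we obtain an operator $L^\circ$. It has free boundary conditions on these faces and periodic ones in the other directions. Let $\Pi_1$, $\Pi_N$ be multiplication by the indicators of the two faces, and let $\Pi=\Pi_1+\Pi_N$.

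The \emph{open crystal} has friction $\gamma>0$ and bath temperatures $T_1>T_N>0$. Its displacements $q$ and velocities $v$ satisfy
\begin{equation}\label{sde}
\begin{split}
dq&=v\,dt,\\
M\,dv&=-(L^\circ q+\gamma\Pi v)\,dt+\bigl(\sqrt{2\gamma T_1}\,\Pi_1+\sqrt{2\gamma T_N}\,\Pi_N\bigr)dW,
\end{split}
\end{equation}
where $W$ is a standard Brownian motion in $\mathbb R^\Lambda$. Let $J_N$ be the mean power delivered to the cold bath in the stationary state, divided by the area $N^{d-1}$. It is a function of the masses. Fourier's law would mean that $NJ_N/(T_1-T_N)$ has a finite positive limit.

The \emph{closed crystal} is the system $M\partial_t^2q=-Lq$. Its total energy current in the first direction is
\begin{equation}\label{j}
j=-\sum_{x}v(x)(\partial q)(x),\qquad(\partial q)(x)=\tfrac12\bigl(q(x^+)-q(x^-)\bigr),
\end{equation}
where $x^\pm=x\pm(1,0,\dots,0)$. The Green--Kubo integral is
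\begin{equation}\label{gk}
\kappa_N(t)=\frac1{2tN^dT^2}\Bigl\langle\Bigl(\int_0^tj(\tau)\,d\tau\Bigr)^2\Bigr\rangle_T.
\end{equation}
Here the initial data are averaged over the Gibbs measure at temperature $T$; the result does not depend on $T$. The Green--Kubo conductivity is obtained by letting first $N\to\infty$ and then $t\to\infty$.

\emph{We want to bound $J_N$ and $\kappa_N(t)$ from below.}

\subsection{Main results}
We prove that, for large $N$ and with probability at least $1-e^{-\sqrt N}$,
\begin{equation}\label{main1}
J_N\ge c\,(T_1-T_N)\,N^{-d/(d+1)}.
\end{equation}
So the conductivity of the sample grows at least like $N^{1/3}$ for $d=2$, and at least like $N^{1/4}$ for $d=3$. Our second result involves no baths and no boundary:
\begin{equation}\label{main2}
\E\,\kappa_N(t)\ge c\,t^{1/(d+1)},\qquad t_0\le t\le N.
\end{equation}
Hence the Green--Kubo conductivity is infinite in every dimension $d\ge2$. The constants are uniform over all laws of the masses in $[m_-,m_+]$. We do not prove matching upper bounds.

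\subsection{Survey}
For equal masses the current does not tend to zero as $N\to\infty$ \cite{RLL,Na}. Chains with random masses were studied by Casher and Lebowitz \cite{CL} and by Rubin and Greer \cite{RG}. Verheggen \cite{V} proved the law $N^{-1/2}$ for the Rubin--Greer model. Ajanki and Huveneers \cite{AH} proved the law $N^{-3/2}$ for the Casher--Lebowitz chain, whose ends are fixed. These proofs use products of random $2\times2$ matrices and are confined to $d=1$.

For $d=2,3$ the closest work is that of Chaudhuri, Kundu, Roy, Dhar, Lebowitz, and Spohn \cite{C+}. It is based on kinetic theory, localization heuristics, and simulations. For free faces it predicts $J_N\sim N^{-d/(d+1)}$, for the following reason. By Rayleigh's law, a wave with small wave number $k$ has a mean free path of order $k^{-d-1}$. So the waves with $k\lesssim N^{-1/(d+1)}$ should cross the sample, and they make up a fraction $N^{-d/(d+1)}$ of all modes. We are not aware of an earlier proof, for any $d\ge2$, that $NJ_N$ or the Green--Kubo integral diverges at fixed disorder.

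Several rigorous results on waves in random media are related to ours. Lukkarinen and Spohn \cite{LS} derived a linear Boltzmann equation for a three-dimensional crystal in the limit of vanishing mass disorder. Benoit and Gloria \cite{BG} and Duerinckx, Gloria, and Ruf \cite{DGR} used approximate Bloch waves to treat continuous media with fixed disorder. Their estimates follow a wave over a distance of order at most $k^{-1-d/2}$. In the above count this would give $N^{-2d/(d+2)}$, which does not beat $N^{-1}$ for any $d\ge2$. Black, Drogin, and Hern\'andez \cite{BDH} reached diffusive scales for the weakly disordered Anderson model. Our problem resembles that model, but at the very edge of its spectrum.

\subsection{Method}
The last step in the proof of \eqref{main2} uses an idea of Meshkova \cite{M}. She writes a periodic hyperbolic equation as a first order system and repeats the proof of the Trotter--Kato theorem with a corrector inserted between the exact and the effective groups. The non-stationary error is then controlled by a stationary one. If the effective group acts on a plane wave as $e^{-i\omega t}$, and $\Psi$ is the corrected wave, the identity behind this argument reads
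\begin{equation}\label{TK}
e^{t\mathfrak A}\Psi-e^{-i\omega t}\Psi=\int_0^te^{(t-\tau)\mathfrak A}(\mathfrak A+i\omega)\Psi\,e^{-i\omega\tau}\,d\tau.
\end{equation}
For the closed crystal we use \eqref{TK} as it stands. For the open crystal we use a resolvent identity, with the same corrector. The corrected wave violates the boundary conditions, but friction absorbs this error.

In \cite{M} the stationary estimate is quoted from elliptic theory. Here we have to prove it. We define the corrector through the resolvent at a distance of order $k^{d+2}$ from the real axis. Its variance is controlled by the second moment of the local density of states. Conversely, a small variance bounds the mean density of states. We close this loop by induction on the distance from the real axis.

Bounding a corrector by resampling the medium is standard in stochastic homogenization \cite{GO}. Concentration of resolvent entries is central in \cite{BDH}. To avoid logarithmic losses, we give up half of the available moments at each step of the induction. This device comes from random matrix theory, see Cacciapuoti, Maltsev, and Schlein \cite{CMS}.

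\subsection{Plan of the paper}
Section~\ref{s1} collects known inequalities and elementary properties of the resolvent and the corrector. In Section~\ref{s2} we state the main theorems and derive them from a stationary result, Theorem~\ref{Tcor}. That theorem is proved in Section~\ref{s3}.

\subsection{Notation}
The inner product and the norm in $\ell^2(\Lambda)$ are $(\cdot,\cdot)$ and $\|\cdot\|$. The Hilbert--Schmidt norm is $\|\cdot\|_\HS$. We write $x=(x_1,x^\perp)$ and $\xi=(\xi_1,\xi^\perp)$. For a random variable $Z$ and a random function $f$ on $\Lambda$, we put
$$\|Z\|_p=(\E|Z|^p)^{1/p},\qquad\|f\|_\av=(N^{-d}\,\E\|f\|^2)^{1/2}.$$
We call $f$ \emph{stationary} if $f(x)=F(m_{\cdot+x})$ for some function $F$. In this case $\langle f\rangle:=\E f(0)=N^{-d}\E\sum_xf(x)$.

Positive constants $c$, $C$ depend only on $d$ and $m_\pm$, and also on $\gamma$ when the open crystal is considered. Any other dependence is indicated. The notation $A\asymp B$ means $cB\le A\le CB$.

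\section{Preliminaries. Known results}\label{s1}

\subsection{Plane waves}
Let $\Lambda^*=(2\pi/N)\mathbb Z^d\cap(-\pi,\pi]^d$ and $e_\xi(x)=e^{i\xi\cdot x}$. For $\xi\in\Lambda^*$ we have $Le_\xi=\ell(\xi)e_\xi$, where $\ell(\xi)=4\sum_j\sin^2(\xi_j/2)\asymp|\xi|^2$. Since $d\ge2$, dyadic summation gives
\begin{equation}\label{log}
N^{-d}\sum_{\xi\in\Lambda^*}(\ell(\xi)+r^2)^{-1}\le C\log(2/r),\qquad N^{-1}\le r\le1.
\end{equation}
By Taylor's formula,
\begin{equation}\label{lup}
|\ell(\xi)-\ell(\xi')|\le2|\xi-\xi'|\,\ell(\xi)^{1/2}+|\xi-\xi'|^2,\qquad\xi,\xi'\in\mathbb R^d.
\end{equation}
If $\xi$ and $\xi'$ differ only in the $j$th coordinate and $|\xi_j|,|\xi_j'|\le\pi/2$, then
\begin{equation}\label{llow}
|\ell(\xi)-\ell(\xi')|\ge c\,|\xi_j+\xi_j'|\,|\xi-\xi'|.
\end{equation}

\subsection{Concentration inequalities}
The first part of the next statement follows from \cite[Theorem 2]{BBLM}, applied to the real and imaginary parts of $Z$. The second part is McDiarmid's inequality \cite{McD}.

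\begin{proposition}\label{Pconc}
Let $Z=Z(m)$ be a bounded function of the masses. Suppose that $|Z(m')-Z(m)|\le\Delta_x(m)$ whenever $m'$ differs from $m$ only at $x$.

$1^\circ$. For $p\ge2$ we have $\|Z-\E Z\|_p\le C\sqrt p\,\|(\sum_x\Delta_x^2)^{1/2}\|_p$, with an absolute constant $C$.

$2^\circ$. If $Z$ is real and all $\Delta_x$ equal a constant $\Delta$, then
$$\mathbb P(Z\le\E Z-u)\le\exp\bigl(-2u^2/(N^d\Delta^2)\bigr),\qquad u>0.$$
\end{proposition}

\subsection{The resolvent}
The operator $M^{-1}L$ is selfadjoint for the inner product $(f,g)_M=(Mf,g)$. Let $\varphi_j$ be a real orthonormal basis of its eigenfunctions, with eigenvalues $\nu_j^2\le4d/m_-$, $\nu_j\ge0$. For $h=\Im\zeta>0$ put
$$G=(L-\zeta M)^{-1},\qquad G_{xy}=\sum_j\frac{\varphi_j(x)\varphi_j(y)}{\nu_j^2-\zeta},\qquad\rho_x=\Im G_{xx}.$$
The matrix $G$ is symmetric, and $\Im G=hG^*MG\ge0$. Therefore
\begin{equation}\label{ward}
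\sum_y|G_{xy}|^2\le\frac{\rho_x}{m_-h},\qquad|\Im G_{xy}|\le(\rho_x\rho_y)^{1/2}.
\end{equation}
We shall take
\begin{equation}\label{zeta}
\zeta=r^2+ih,\qquad N^{-1}\le r\le1,\qquad0<h\le r^2,
\end{equation}
and use the notation
\begin{equation}\label{theta}
\theta=\frac{r^{d+2}}h+r,\qquad\rho_*=\frac{h\theta}{r^4}=r^{d-2}+\frac h{r^3}.
\end{equation}

\begin{lemma}\label{Ldet}
Under condition \eqref{zeta}, we have $|G_{xy}|\le C\theta r^{-2}$ for all $x$, $y$ and all masses in $[m_-,m_+]$.
\end{lemma}

\begin{proof}
Let $u\ge N^{-1}$, and let $S^2=\max_x\sum_{\nu_j\le u}\varphi_j(x)^2$. Then $S$ is the maximum of $\max|f|$ over all $f\in\operatorname{span}\{\varphi_j:\nu_j\le u\}$ with $(f,f)_M\le1$. For such $f$, the function $u^{-2}M^{-1}Lf$ is again of this kind. Hence $\max|Lf|\le m_+u^2S$.

Take $\tau=(2m_+u^2)^{-1}$. The heat semigroup of $L$ contracts the maximum norm, so
$$\max|f|\le\max|e^{-\tau L}f|+\tau\max|Lf|\le C\Bigl(N^{-d}\sum_\xi e^{-2\tau\ell(\xi)}\Bigr)^{1/2}+\frac S2\le Cu^{d/2}+\frac S2.$$
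Thus $S^2\le Cu^d$. Separating the terms with $\nu_j\le2r$ and summing the others dyadically, we get
$$\sum_j\frac{\varphi_j(x)^2}{|\nu_j^2-\zeta|}\le C\frac{r^d}h+C\log\frac2r\le C\theta r^{-2}.$$
It remains to apply the Cauchy inequality.
\end{proof}

\subsection{The corrector}
Let $\xi\in\Lambda^*$ and $h=\Im\zeta>0$. The function $e_{-\xi}Ge_\xi$ is stationary. Its mean
$$g(\xi,\zeta)=N^{-d}\,\E(Ge_\xi,e_\xi)$$
has positive imaginary part. We define $D=D(\xi,\zeta)$, the \emph{corrector} $\chi=\chi(\xi,\zeta)$, and its variance $\sigma=\sigma(\xi,\zeta)$ by
$$D=1/g,\qquad\psi=1+\chi=D\,e_{-\xi}Ge_\xi,\qquad\sigma=\langle|\chi|^2\rangle.$$
Let $L_\xi=e_{-\xi}Le_\xi$. This is the Fourier multiplier with symbol $\ell(\xi+\cdot)$. We have
\begin{equation}\label{cell}
(L_\xi-\zeta M)\psi=D,\qquad\langle\chi\rangle=0.
\end{equation}
Multiply \eqref{cell} in turn by $\overline\psi$, by $1$, and by $\overline\chi$, and average. This gives
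$$-\Im D=h\langle m|\psi|^2\rangle,\qquad D=\ell(\xi)-\zeta\overline m-\zeta\langle m\chi\rangle,\qquad\langle L_\xi\chi\cdot\overline\chi\rangle=\zeta\langle m\psi\overline\chi\rangle.$$
Since $\langle|\psi|^2\rangle=1+\sigma$, it follows that
\begin{gather}
|D|\ge m_-h,\qquad\Im g\le m_+h(1+\sigma)|D|^{-2},\label{imD}\\
|D-\ell(\xi)+\zeta\overline m|\le m_+|\zeta|\sigma^{1/2},\label{reD}\\
\|L^{1/2}(e_\xi\chi)\|_\av^2=\|L_\xi^{1/2}\chi\|_\av^2\le C|\zeta|\sigma^{1/2}\quad\text{if }\sigma\le1.\label{grad}
\end{gather}

We shall never compute $D$. The next lemma says that its increments are the expected ones. It requires $\sigma$ to be small only at the two points being compared.

\begin{lemma}\label{Lcomp}
Let $D$, $\sigma$ correspond to $(\xi,\zeta)$, and let $D'$, $\sigma'$ correspond to $(\xi',\zeta')$. If $\sigma,\sigma'\le\sigma_0\le1$, then
\begin{multline*}
\bigl|D-D'-\ell(\xi)+\ell(\xi')+\overline m(\zeta-\zeta')\bigr|\\
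\le C\sigma_0^{1/2}\bigl(|\xi-\xi'|(|\zeta|^{1/2}+|\xi-\xi'|)+|\zeta-\zeta'|\bigr).
\end{multline*}
\end{lemma}

\begin{proof}
Let $\chi^*=\overline{\chi(-\xi',\zeta')}$ and $\psi^*=1+\chi^*$. The law of the masses is invariant under $x\mapsto-x$. Hence $\langle|\chi^*|^2\rangle=\sigma'$ and $(L_{\xi'}-\overline{\zeta'}M)\psi^*=\overline{D'}$. Pair this equation with $\psi$, pair \eqref{cell} with $\psi^*$, and subtract. The correctors have mean zero, so
$$D-D'=\ell(\xi)-\ell(\xi')+\langle(L_\xi-L_{\xi'})\chi\cdot\overline{\chi^*}\rangle-(\zeta-\zeta')\langle m\psi\overline{\psi^*}\rangle.$$
Here $|\langle m\psi\overline{\psi^*}\rangle-\overline m|\le C\sigma_0^{1/2}$. By \eqref{lup} and \eqref{grad},
$$\|(L_\xi-L_{\xi'})\chi\|_\av\le C|\xi-\xi'|(|\zeta|^{1/2}+|\xi-\xi'|).$$
Since $\|\chi^*\|_\av\le\sigma_0^{1/2}$, the lemma follows.
\end{proof}

\section{Problem setting. Main results}\label{s2}

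\subsection{The generators}
We consider pairs $\Phi=(q,v)$ of functions on $\Lambda$, with $q$ taken modulo constants. Let $\mathfrak H$ be the space of such pairs with the energy norm $\|\Phi\|_{\mathfrak H}^2=(Lq,q)+(Mv,v)$. The generators of the closed and the open crystals are
$$\mathfrak A=\begin{pmatrix}0&I\\-M^{-1}L&0\end{pmatrix},\qquad\mathfrak A^\circ=\begin{pmatrix}0&I\\-M^{-1}L^\circ&-\gamma M^{-1}\Pi\end{pmatrix}.$$

The group $e^{t\mathfrak A}$ is unitary in $\mathfrak H$. Define a selfadjoint operator $\mathcal J$ by $(\mathcal J\Phi,\Phi)_{\mathfrak H}=-\Re(\partial q,v)$, cf.~\eqref{j}. Its norm is at most $C$. Its trace is zero, because it is off-diagonal. At $T=1$ the Gibbs measure is the standard Gaussian measure on the real part of $\mathfrak H$. By the formula for the variance of a Gaussian quadratic form, \eqref{gk} becomes
\begin{equation}\label{gk2}
\kappa_N(t)=tN^{-d}\|\mathcal J_t\|_\HS^2,\qquad\mathcal J_t=\frac1t\int_0^te^{-\tau\mathfrak A}\mathcal Je^{\tau\mathfrak A}\,d\tau.
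\end{equation}

Along the flow of $\mathfrak A^\circ$, the quantity $(L^\circ q,q)+(Mv,v)$ decreases at the rate $2\gamma\|\Pi v\|^2$. So an eigenvector with a purely imaginary eigenvalue $i\omega$ must satisfy $\Pi v=0$.

If $\omega\ne0$, then $(L^\circ-\omega^2M)v=0$, and $v$ vanishes on the layers $x_1=2,3,\dots$ successively. If $\omega=0$, then $v$ is constant, so $v=0$ and $L^\circ q=0$. In both cases the eigenvector is zero. Thus the spectrum of $\mathfrak A^\circ$ lies in the open left half-plane, and \eqref{sde} has a unique stationary state.

By It\^o's formula, the power delivered to the cold bath is the stationary mean of $\gamma\sum_{x_1=N}(v(x)^2-T_N/m_x)$. It is linear in $(T_1,T_N)$. It vanishes for $T_1=T_N$, since the stationary state is then the Gibbs measure. Writing the stationary solution as a stochastic integral, we obtain the standard formula
\begin{equation}\label{J}
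J_N=2\gamma^2(T_1-T_N)N^{1-d}\int_0^\infty\|\Pi_NR(t)\Pi_1\|_\HS^2\,dt.
\end{equation}
Here $R(t)f$ is the velocity component of $e^{t\mathfrak A^\circ}(0,M^{-1}f)$. The Laplace transform of $R$ is the symmetric matrix
$$Y(s)=(s^{-1}L^\circ+sM+\gamma\Pi)^{-1},\qquad\Re s>0.$$
If $\Re s=\eta>0$ and $v=Y(s)f$, then
\begin{equation}\label{diss}
\gamma\|\Pi v\|^2+\eta m_-\|v\|^2\le\Re(f,v).
\end{equation}
In operator norms this implies
\begin{equation}\label{Y}
\|\Pi Y(s)\Pi\|\le\gamma^{-1},\qquad\|Y(s)\|\le C\eta^{-1},\qquad\|\Pi Y(s)\|\le C\eta^{-1/2}.
\end{equation}

\subsection{Lower bounds for the conductivity}

\begin{theorem}\label{T1}
Let $d\ge2$. There exist $c>0$ and $N_0$, depending only on $d$, $m_\pm$, and $\gamma$, such that for $N\ge N_0$
$$\mathbb P\bigl(J_N\ge c\,(T_1-T_N)N^{-d/(d+1)}\bigr)\ge1-e^{-\sqrt N}.$$
\end{theorem}

The Borel--Cantelli lemma gives the following consequence.

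\begin{corollary}
If the masses for all $N$ are taken from one independent identically distributed family on $\mathbb Z^d$, then almost surely
$$\liminf_{N\to\infty}N^{-1/(d+1)}\,\frac{NJ_N}{T_1-T_N}\ge c.$$
In particular, Fourier's law fails.
\end{corollary}

\begin{theorem}\label{T2}
Let $d\ge2$. There exist $c>0$ and $t_0$, depending only on $d$ and $m_\pm$, such that $\E\,\kappa_N(t)\ge c\,t^{1/(d+1)}$ for $t_0\le t\le N$.
\end{theorem}

These theorems are proved in Subsections~\ref{ssT2} and~\ref{ssT1}.

\subsection{The stationary estimate}
Both proofs rest on the following result. It is important that $C_*$ does not depend on $a$ and $\delta$.

\begin{theorem}\label{Tcor}
There is a constant $C_*=C_*(d,m_\pm)\ge1$ with the following property. For any $a,\delta\in(0,1]$ there exist $c_0,\eta_0>0$, depending only on $a$, $\delta$, $d$, $m_\pm$, such that the following holds. Let
$$0<\eta\le\eta_0,\qquad N\ge a/\eta,\qquad k=(c_0\eta)^{1/(d+1)}.$$
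Then there are a nonrandom set
$$\Xi\subset\{\xi\in\Lambda^*:\ k\le\xi_1\le2k,\ |\xi_j|\le k\text{ for }j\ge2\},\qquad\#\Xi\ge(Nk)^d/C_*,$$
nonrandom frequencies $\omega_\xi\in[k/C_*,C_*k]$, and stationary functions $\chi_\xi$, $\xi\in\Xi$, such that $U_\xi=e_\xi(1+\chi_\xi)$ satisfies
\begin{gather}
\|\chi_\xi\|_\av+k^{-1}\|L^{1/2}(e_\xi\chi_\xi)\|_\av\le\delta,\label{c1}\\
\|(L-\omega_\xi^2M)U_\xi\|_\av\le C_*k\eta.\label{c2}
\end{gather}
Moreover, if $\xi,\xi'\in\Xi$ differ only in the first coordinate, then
\begin{equation}\label{c3}
|\xi-\xi'|\le C_*(\eta+|\omega_\xi-\omega_{\xi'}|).
\end{equation}
\end{theorem}

The proof is given in Subsection~\ref{ssTcor}. After decreasing $\eta_0$, we may assume that $k\le1/2$, $\eta\le k/(2C_*)$, and $Nk\ge1$.

\subsection{Proof of Theorem~\ref{T2}}\label{ssT2}
Apply Theorem~\ref{Tcor} with $a=\delta$ and $\eta=\delta/t$, where $\delta$ will be fixed below. This is possible if $\delta/\eta_0\le t\le N$. For $\xi\in\Xi$ put
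$$\Phi_\xi=k^{-1}N^{-d/2}(e_\xi,-i\omega_\xi e_\xi),\qquad\Psi_\xi=k^{-1}N^{-d/2}(U_\xi,-i\omega_\xi U_\xi).$$
Then
$$(\mathfrak A+i\omega_\xi)\Psi_\xi=-k^{-1}N^{-d/2}\bigl(0,\,M^{-1}(L-\omega_\xi^2M)U_\xi\bigr).$$
By \eqref{c1} and \eqref{c2},
$$\E\|\Psi_\xi-\Phi_\xi\|_{\mathfrak H}\le C\delta,\qquad\E\|(\mathfrak A+i\omega_\xi)\Psi_\xi\|_{\mathfrak H}\le C\eta.$$
Identity \eqref{TK} is obtained by differentiating $e^{(t-\tau)\mathfrak A}\Psi e^{-i\omega\tau}$ in $\tau$. Together with unitarity, it yields
\begin{equation}\label{life}
\E\|e^{\tau\mathfrak A}\Phi_\xi-e^{-i\omega_\xi\tau}\Phi_\xi\|_{\mathfrak H}\le C(\delta+\eta\tau)\le C\delta,\qquad0\le\tau\le t.
\end{equation}

We have $\|\Phi_\xi\|_{\mathfrak H}\le C$ and $(\mathcal J\Phi_\xi,\Phi_\xi)_{\mathfrak H}=k^{-2}\omega_\xi\sin\xi_1\ge(2C_*)^{-1}$. So \eqref{life} implies
$$\E(\mathcal J_t\Phi_\xi,\Phi_\xi)_{\mathfrak H}\ge(2C_*)^{-1}-C\delta.$$
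Fix $\delta$ so that the right-hand side is at least $(4C_*)^{-1}$.

The plane waves are orthogonal in $\ell^2(\Lambda)$ and $M\le m_+$. Hence the map $S:(b_\xi)\mapsto\sum b_\xi\Phi_\xi$ from $\ell^2(\Xi)$ to $\mathfrak H$ has norm at most $C$. Consequently,
$$C\,\E\|\mathcal J_t\|_\HS^2\ge\E\|S^*\mathcal J_tS\|_\HS^2\ge\sum_{\xi\in\Xi}\bigl(\E(\mathcal J_t\Phi_\xi,\Phi_\xi)_{\mathfrak H}\bigr)^2\ge c(Nk)^d.$$
By \eqref{gk2}, $\E\kappa_N(t)\ge ctk^d\ge ct^{1/(d+1)}$.\qed

\subsection{Proof of Theorem~\ref{T1}}\label{ssT1}
Apply Theorem~\ref{Tcor} with $\eta=a/N$ and $N$ large. The numbers $a$ and $\delta$ will be fixed in Lemma~\ref{Ltrans}. Put
$$F=\int_{k/(2C_*)}^{2C_*k}\|\Pi_NY(\eta-i\omega)\Pi_1\|_\HS^2\,d\omega.$$
Insert the factor $e^{-2\eta t}\le1$ into \eqref{J} and use Plancherel's theorem. This gives
\begin{equation}\label{JF}
J_N\ge\pi^{-1}\gamma^2(T_1-T_N)N^{1-d}F.
\end{equation}
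We first bound $\E F$ from below, and then show that $F$ is concentrated.

Let $n=N^{d-1}$. The functions $u_{\xi^\perp}=n^{-1/2}\Pi_1e^{i\xi^\perp\cdot x^\perp}$ form an orthonormal basis in the range of $\Pi_1$.

\begin{lemma}\label{Ltrans}
One can fix $a$ and $\delta$, depending only on $d$, $m_\pm$, $\gamma$, so that $a<2/C_*$ and
$$\E\|\Pi_NY(\eta-i\omega)u_{\xi^\perp}\|^2\ge c\qquad\text{for all }\xi\in\Xi,\ |\omega-\omega_\xi|\le\eta.$$
\end{lemma}

\begin{proof}
Let $s=\eta-i\omega$. Then $|s|\asymp k$ and $|s^2+\omega_\xi^2|\le Ck\eta$. Write
$$sY(s)^{-1}=L+s^2M+B,\qquad B=L^\circ-L+s\gamma\Pi.$$
The function $Bf$ vanishes outside the two faces, and
\begin{align*}
(Bf)(N,x^\perp)&=s\gamma f(N,x^\perp)+f(1,x^\perp)-f(N,x^\perp),\\
(Bf)(1,x^\perp)&=s\gamma f(1,x^\perp)+f(N,x^\perp)-f(1,x^\perp).
\end{align*}

Let $\widetilde\xi=(-\xi_1,\xi^\perp)$. The law of the masses is invariant under $x_1\mapsto-x_1$. By reflection we obtain a function $U_{\widetilde\xi}=e_{\widetilde\xi}(1+\chi_{\widetilde\xi})$ that satisfies \eqref{c1} and \eqref{c2} with the same frequency $\omega_\xi$. Put $\beta_\pm=s\gamma+e^{\pm i\xi_1}-1$, so that $|\beta_\pm|\le Ck$, and define
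$$U=k^{-1}(\beta_-U_\xi-\beta_+U_{\widetilde\xi}),\qquad U^0=k^{-1}(\beta_-e_\xi-\beta_+e_{\widetilde\xi}),\qquad V=U-U^0.$$
Since $e^{i\xi_1N}=1$, the function $BU^0$ vanishes on the face $x_1=N$. On that face $|U^0|=2k^{-1}\sin\xi_1\ge1$. Thus
\begin{equation}\label{U0}
BU^0=\alpha\sqrt n\,u_{\xi^\perp},\qquad|\alpha|\le Ck,\qquad\|\Pi_NU^0\|\ge\sqrt n.
\end{equation}

By stationarity, the mean squares of $e_\xi\chi_\xi$ and of its differences along bonds do not depend on the site. The same holds for $\widetilde\xi$. So \eqref{c1} also controls them on the faces. Together with \eqref{c2} and $\eta N=a$, this gives
\begin{equation}\label{err}
\begin{gathered}
\E\|\Pi_NV\|^2\le C\delta^2n,\qquad\E\|BV\|^2\le C\delta^2k^2n,\\
\E\|(L+s^2M)U\|^2\le Ck^2\eta^2N^d=Ck^2\eta\,an.
\end{gathered}
\end{equation}

The Laplace transform of \eqref{TK} for $\mathfrak A^\circ$ is the identity $\Psi=(s-\mathfrak A^\circ)^{-1}(s-\mathfrak A^\circ)\Psi$. For $\Psi=(U,sU)$ its velocity component is
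$$sU=Y(s)\bigl(BU^0+BV+(L+s^2M)U\bigr).$$
Apply $\Pi_N$. We estimate the term with $BV=\Pi BV$ by the first inequality in \eqref{Y}, and the last term by the third one. Using \eqref{U0} and \eqref{err} and dividing by $k\sqrt n$, we arrive at
$$1\le C\bigl(\E\|\Pi_NY(s)u_{\xi^\perp}\|^2\bigr)^{1/2}+C(\delta+a^{1/2}).$$
The constants here do not depend on $a$ and $\delta$. It remains to take $a$ and $\delta$ small.
\end{proof}

Now $a$ and $\delta$ are fixed, and $k\asymp N^{-1/(d+1)}$. If two distinct points of $\Xi$ have the same $\xi^\perp$, they are at least $2\pi/N$ apart. By \eqref{c3} and $a<2/C_*$, their frequencies differ by more than $2\eta$. So the corresponding intervals $[\omega_\xi-\eta,\omega_\xi+\eta]$ are disjoint. Expanding the Hilbert--Schmidt norm in the basis $u_{\xi^\perp}$, we get
\begin{equation}\label{EF}
\E F\ge c\,\eta\,\#\Xi\ge c\,N^{d-1}k^d.
\end{equation}

\begin{lemma}\label{Lder}
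For all masses in $[m_-,m_+]$ and all $x$, we have $|\partial F/\partial m_x|\le Ck^3\log N$.
\end{lemma}

\begin{proof}
Let $y=Y(s)\mathbf 1_{\{x\}}$. Since $Y$ is symmetric, $\partial Y/\partial m_x=-s\,yy^{\mathsf T}$. By \eqref{Y}, and by \eqref{diss} with $f=\mathbf 1_{\{x\}}$,
$$\Bigl|\frac{\partial}{\partial m_x}\|\Pi_NY\Pi_1\|_\HS^2\Bigr|\le2|s|\,\|\Pi_NY\Pi_1\|\,\|\Pi_Ny\|\,\|\Pi_1y\|\le2|s|\gamma^{-2}\Re Y_{xx}(s).$$
The function $\Re Y_{xx}$ is nonnegative, bounded, and harmonic in the half-plane $\Re s\ge\eta$. Poisson's formula gives
$$\int_{|\omega|\le2C_*k}\Re Y_{xx}(\eta-i\omega)\,d\omega\le Ck\,Y_{xx}(\eta+k).$$

For real $s>0$ we have $Y(s)\le s(L^\circ+m_-s^2)^{-1}$. The operator $L^\circ$ has an orthonormal eigenbasis of cosines in $x_1$ times exponentials in $x^\perp$, bounded by $\sqrt2N^{-d/2}$. Its eigenvalues are $\ell(\xi)$ with $\xi_1\in\{0,\pi/N,\dots,\pi(N-1)/N\}$. As in \eqref{log}, it follows that $Y_{xx}(\eta+k)\le Ck\log N$. Combining the three estimates proves the lemma.
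\end{proof}

By Proposition~\ref{Pconc}($2^\circ$), Lemma~\ref{Lder}, and \eqref{EF},
$$\mathbb P\bigl(F\le\tfrac12\E F\bigr)\le\exp\Bigl(-\frac{cN^{d-2}k^{2d-6}}{\log^2N}\Bigr)\le\exp\Bigl(-\frac{cN^{(d^2-3d+4)/(d+1)}}{\log^2N}\Bigr).$$
The last power of $N$ is at least $2/3$ for every $d\ge2$. So this probability is at most $e^{-\sqrt N}$ for large $N$. Together with \eqref{JF} and \eqref{EF}, this proves Theorem~\ref{T1}.\qed

\subsection{Discussion of the results}
Only long waves are counted in our proofs. Upper bounds of the same order would require control of the transport at all other frequencies, and we make no claim about this.

The free boundary condition is essential in Lemma~\ref{Ltrans}. Fixed faces reflect long waves almost completely, and for them \cite{C+} predicts a finite conductivity when $d=3$. Our results do not decide that case. Theorem~\ref{T2} shows that such a conductivity could not be given by the Green--Kubo formula.

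\section{Estimates for the corrector}\label{s3}

\subsection{Variance of the corrector}
In Subsections 3.1--3.4 we assume \eqref{zeta} and use notation \eqref{theta}. We need to bound $\sigma$ only on average over $\xi$. Put
$$\mathcal V=hN^{-d}\sum_{\xi\in\Lambda^*}\frac{\sigma(\xi,\zeta)}{|D(\xi,\zeta)|^2}.$$

\begin{proposition}\label{Pmain}
For every $a\in(0,1]$ there exist $\theta_a,C_a>0$, depending only on $a$, $d$, $m_\pm$, such that $\mathcal V\le C_a\theta\rho_*$ whenever $h\ge ar/N$ and $\theta\le\theta_a$.
\end{proposition}

The proof occupies the next three subsections. We work with the normalized local density of states and its moments,
$$X_x=1+\rho_x/\rho_*,\qquad A_p=\|X_0\|_p.$$
We always assume that $\theta\le\theta_0$, where $\theta_0=\theta_0(d,m_\pm)\le1$ is sufficiently small. Note that $r\le\theta$, so $r$ is small as well.

\subsection{Fluctuations}

\begin{lemma}\label{Lfl}
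We have
\begin{gather}
\mathcal V\le C\theta\rho_*A_2^2,\label{f1}\\
A_p\le A_1+C(p\theta)^{1/2}A_{2p}^{3/2},\qquad p\ge2,\label{f2}
\end{gather}
where $C$ does not depend on $p$.
\end{lemma}

\begin{proof}
Change $m_x$ to $m_x+b\in[m_-,m_+]$, and let $G'$ be the new resolvent. The rank one perturbation formula reads
\begin{equation}\label{rank}
G'_{0y}-G_{0y}=\tau\,G_{0x}G_{xy},\qquad\tau=\frac{\zeta b}{1-\zeta bG_{xx}}.
\end{equation}
By Lemma~\ref{Ldet}, $|\zeta bG_{xx}|\le C\theta\le1/2$. Hence
\begin{equation}\label{tau}
|\tau|\le Cr^2,\qquad|\Im\tau|=\frac{\bigl|hb+|\zeta|^2b^2\rho_x\bigr|}{|1-\zeta bG_{xx}|^2}\le C(h+r^4\rho_x).
\end{equation}

Put $w_x=r^4|G_{0x}|^2$. By \eqref{ward} and \eqref{theta},
\begin{equation}\label{w}
\sum_xw_x\le C\theta X_0.
\end{equation}
By translation invariance and the symmetry of $G$, the pair $(w_x,X_x)$ has the same law as $(w_{-x},X_0)$. Therefore, for $q\ge0$,
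\begin{equation}\label{mt}
\E\sum_xw_xX_x^q=\E\sum_xw_xX_0^q\le C\theta\,\E X_0^{q+1}.
\end{equation}

We prove \eqref{f1}. Since $(Ge_\xi)(0)=\psi(0)/D$, Parseval's identity gives
$$\mathcal V=h\sum_y\E|G_{0y}-\E G_{0y}|^2.$$
Apply Proposition~\ref{Pconc}($1^\circ$) with $p=2$ to each $G_{0y}$. By \eqref{rank}, \eqref{tau}, \eqref{ward}, and \eqref{mt},
$$\mathcal V\le Ch\,\E\sum_xw_x\sum_y|G_{xy}|^2\le C\rho_*\,\E\sum_xw_xX_x\le C\theta\rho_*A_2^2.$$

We turn to \eqref{f2}. By \eqref{rank}, the change of $\rho_0$ is $\Im(\tau G_{0x}^2)$. Its modulus is at most
$$|G_{0x}|\bigl(|\Im\tau|\,|G_{0x}|+2|\tau|\,|\Im G_{0x}|\bigr).$$
By Lemma~\ref{Ldet} and \eqref{tau}, $|\Im\tau|\,|G_{0x}|\le Cr^2(\rho_*+\rho_x)$. By \eqref{ward}, $|\tau|\,|\Im G_{0x}|\le Cr^2(\rho_0+\rho_x)$. Thus the change of $X_0$ is at most
$$\Delta_x=Cw_x^{1/2}(X_0+X_x).$$
Let $q=p/2\ge1$. H\"older's inequality and \eqref{w} give
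$$\Bigl(\sum_x\Delta_x^2\Bigr)^q\le C^q(\theta X_0)^{q-1}\sum_xw_x(X_0+X_x)^{2q}\le C^q\theta^{q-1}\sum_xw_x\bigl(X_0^{3q-1}+X_x^{3q-1}\bigr).$$
By \eqref{mt}, the expectation of the right-hand side is at most $(C\theta)^q\,\E X_0^{3q}$. Now Proposition~\ref{Pconc}($1^\circ$) yields
$$\|X_0-\E X_0\|_p\le C(p\theta)^{1/2}A_{3p/2}^{3/2}.$$
Since $A_{3p/2}\le A_{2p}$, this implies \eqref{f2}.
\end{proof}

\subsection{The mean density of states}

\begin{lemma}\label{Ldos}
If $h\ge ar/N$ with $a\in(0,1]$, then $A_1\le Ca^{-1}+C\theta A_2^2$.
\end{lemma}

\begin{proof}
Let $\mathcal G=\{\xi\in\Lambda^*:\sigma(\xi,\zeta)\le\sigma_1\}$, where $\sigma_1=\sigma_1(d,m_\pm)\le1$ is small. We have $\E\rho_0=N^{-d}\sum_\xi\Im g(\xi,\zeta)$. So, by \eqref{imD},
$$\E\rho_0\le m_+hN^{-d}\sum_{\xi\in\mathcal G}|D|^{-2}+m_+(1+\sigma_1^{-1})\,\mathcal V.$$
In view of \eqref{f1}, it suffices to prove that
\begin{equation}\label{good}
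hN^{-d}\sum_{\xi\in\mathcal G}|D|^{-2}\le Ca^{-1}\rho_*.
\end{equation}

By \eqref{reD}, for small $\sigma_1$ we have $|\Re D-\ell(\xi)+\overline mr^2|\le\overline mr^2/4$ on $\mathcal G$. If $\ell(\xi)\notin[\overline mr^2/2,\,2\overline mr^2]$, it follows that $|D|\ge c(\ell(\xi)+r^2)$. By \eqref{log}, such points contribute at most
$$Chr^{-2}\log(2/r)\le Chr^{-3}\le C\rho_*.$$

The remaining points of $\mathcal G$ satisfy $|\xi|\asymp r$. For each of them there are an index $j$ and a sign such that $\pm\xi_j\ge cr$. Group these points according to $j$, the sign, and the other $d-1$ coordinates. There are at most $C(Nr)^{d-1}$ groups.

Let $\xi$, $\xi'$ belong to one group. If $\sigma_1$ is small, then \eqref{llow} and Lemma~\ref{Lcomp} with $\zeta'=\zeta$ give
$$|D(\xi,\zeta)-D(\xi',\zeta)|\ge cr|\xi-\xi'|.$$
Take for $\xi'$ a point of the group at which $|D|$ is least. Then the left-hand side is at most $2|D(\xi,\zeta)|$. Together with \eqref{imD}, this shows that
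$$|D(\xi,\zeta)|\ge c\max\{h,\,r|\xi-\xi'|\}.$$
The points of a group lie on a line and are at least $2\pi/N$ apart. So the sum of $|D|^{-2}$ over a group is at most $C(h^{-2}+N/(rh))$. All groups together contribute at most
$$ChN^{-d}(Nr)^{d-1}\Bigl(\frac1{h^2}+\frac N{rh}\Bigr)=Cr^{d-2}\Bigl(\frac r{Nh}+1\Bigr)\le Ca^{-1}\rho_*.$$
This proves \eqref{good}.
\end{proof}

\subsection{Proof of Proposition~\ref{Pmain}}
We keep $r$ fixed and indicate the dependence on $h$. Let $Q=4^d$. The spectral representation of $G$ shows that $\rho_0(h)\le Q\rho_0(Qh)$. Also $\rho_*(Qh)\le Q\rho_*(h)$. Hence
\begin{equation}\label{mono}
A_p(h)\le Q^2A_p(Qh)\qquad\text{for all }p.
\end{equation}

Put $h_n=Q^nh$ and $p_n=2^{n+1}$ for $0\le n\le n_*$, where $n_*$ is defined by $r^2/Q<h_{n_*}\le r^2$. Lemmas~\ref{Lfl} and~\ref{Ldos} apply at every $h_n$, because $h_n\ge ar/N$ and $\theta(h_n)\le\theta(h)$.

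Since $\theta(h)\le1$, we have $h\ge r^{d+2}$. So $Q^n\le r^{-d}$, that is, $2^n\le r^{-1/2}$. Therefore
\begin{equation}\label{ptheta}
p_n\theta(h_n)=2^{n+1}\Bigl(Q^{-n}\frac{r^{d+2}}h+r\Bigr)\le2\theta(h)+2r^{1/2}\le4\theta_a^{1/2}.
\end{equation}
Thus the growth of the order of the moments is compensated by the growth of $h_n$.

By Lemma~\ref{Ldet} and \eqref{theta}, we always have $\rho_0\le C\rho_*r^2/h$. In particular, $A_p(h_{n_*})\le C_1$ for all $p$, with $C_1=C_1(d,m_\pm)$. Let $C_2a^{-1}$ be the first term in the bound of Lemma~\ref{Ldos}, and put
$$K=\max\{C_1,\,C_2a^{-1}+1\}.$$
We prove by downward induction on $n$ that $A_{p_n}(h_n)\le K$.

This holds for $n=n_*$. Suppose that it holds for $n+1$. Then $A_{2p_n}(h_n)\le Q^2K$ by \eqref{mono}. By \eqref{f2}, Lemma~\ref{Ldos}, and \eqref{ptheta},
$$A_{p_n}(h_n)\le C_2a^{-1}+C\theta_a(Q^2K)^2+C\theta_a^{1/4}(Q^2K)^{3/2}.$$
The right-hand side is at most $K$ if $\theta_a$ is small enough in terms of $a$, $d$, $m_\pm$. This completes the induction.

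For $n=0$ we get $A_2(h)\le K$. Now \eqref{f1} gives $\mathcal V\le CK^2\theta\rho_*$.\qed

\subsection{Proof of Theorem~\ref{Tcor}}\label{ssTcor}
Let $\Xi_0$ be the set of all $\xi\in\Lambda^*$ with $k\le\xi_1\le2k$ and $|\xi_j|\le k$ for $j\ge2$. Put
$$h=k\eta=k^{d+2}/c_0.$$
We shall choose first $c_0$ and then $\eta_0$. For fixed $c_0$, the quantities $k$, $h/k^2$, and $(Nk)^{-1}\le\eta/(ak)$ tend to zero with $\eta$. In particular, $\#\Xi_0\asymp(Nk)^d$ and $\ell(\xi)\asymp k^2$ on $\Xi_0$ if $\eta_0$ is small.

\begin{lemma}\label{Lwin}
There is $C_3=C_3(d,m_\pm)\ge1$ such that, for $I=[k^2/C_3^2,\,C_3^2k^2]$, $\xi\in\Xi_0$, and $h\le k^2/C_3^2$,
$$\int_I\Im g(\xi,\lambda+ih)\,d\lambda\ge\frac{\pi}{16m_+}.$$
\end{lemma}

\begin{proof}
Let $\mu$ be the measure with masses $N^{-d}|(\varphi_j,e_\xi)|^2$ at the points $\nu_j^2$. Then
$$g(\xi,\zeta)=\E\int(u-\zeta)^{-1}\,d\mu(u).$$
Write $\ell=\ell(\xi)>0$. From $\ell\,(\varphi_j,e_\xi)=\nu_j^2(\varphi_j,e_\xi)_M$ we see that $\mu(\{0\})=0$. Parseval's identity for the basis $\varphi_j$ then gives
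$$\int d\mu\le\frac1{m_-},\qquad\int\frac{d\mu}u=\frac1\ell,\qquad\int\frac{d\mu}{u^2}\le\frac{m_+}{\ell^2}.$$
So each of the regions $u<\ell/(4m_+)$ and $u>4\ell/m_-$ contributes at most $1/(4\ell)$ to the middle integral. It follows that
$$\mu\bigl([\ell/(4m_+),\,4\ell/m_-]\bigr)\ge\frac1{8m_+}.$$
For a suitable $C_3$ and every $u$ in this interval, we have $[u-h,u+h]\subset I$. Then $\int_Ih|u-\lambda-ih|^{-2}\,d\lambda\ge\pi/2$, and the lemma follows.
\end{proof}

\emph{Choice of the wave vectors.} Let $\lambda=r^2\in I$ and $\zeta=\lambda+ih$. If $\eta_0$ is small, then \eqref{zeta} holds and $k\le c_0$. Hence
$$\theta\le Cc_0,\qquad\rho_*=h\theta r^{-4}\le Ck^{d-2}.$$
Also $h\ge ak/N\ge a'r/N$, where $a'=a/C_3$. For small $c_0$, Proposition~\ref{Pmain} gives $\mathcal V\le CC_{a'}c_0k^{d-2}$.

Integrate this bound over $\lambda\in I$. By Markov's inequality, at least half of the points $\xi\in\Xi_0$ satisfy
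\begin{equation}\label{sel}
\int_I\frac{h\,\sigma(\xi,\lambda+ih)}{|D(\xi,\lambda+ih)|^2}\,d\lambda\le CC_{a'}c_0.
\end{equation}
Let $\Xi$ be the set of these points. It is nonrandom, and $\#\Xi\ge c(Nk)^d$.

\emph{Choice of the frequencies.} Let $\sigma_0=c_1\delta^4$, where $c_1=c_1(d,m_\pm)\le1$ is small. For $\xi\in\Xi$ consider the compact set
$$I_\xi=\{\lambda\in I:\sigma(\xi,\lambda+ih)\le\sigma_0\}.$$
By \eqref{imD} and \eqref{sel}, the integral of $\Im g$ over $I\setminus I_\xi$ is at most $C\sigma_0^{-1}C_{a'}c_0$. Fix $c_0$ so small that this is at most $\pi/(32m_+)$. Then Lemma~\ref{Lwin} and \eqref{imD} give
\begin{equation}\label{mass}
\int_{I_\xi}h\,|D(\xi,\lambda+ih)|^{-2}\,d\lambda\ge c,
\end{equation}
where $c$ does not depend on $a$ and $\delta$.

Let $\lambda_\xi$ be a point of $I_\xi$ at which $|D|$ is least, and let $D_\xi$ be the value of $D$ there. If $c_1$ is small, Lemma~\ref{Lcomp} with $\xi'=\xi$ shows that
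$$|D(\xi,\lambda+ih)-D_\xi|\ge\tfrac12\overline m\,|\lambda-\lambda_\xi|,\qquad\lambda\in I_\xi.$$
Hence $|D|\ge\max\{|D_\xi|,\,\overline m|\lambda-\lambda_\xi|/4\}$ on $I_\xi$. So the integral in \eqref{mass} is at most $Ch/|D_\xi|$. We conclude that
\begin{equation}\label{shell}
|D_\xi|\le Ch=Ck\eta.
\end{equation}
Put $\omega_\xi=\lambda_\xi^{1/2}\in[k/C_3,C_3k]$ and $\chi_\xi=\chi(\xi,\lambda_\xi+ih)$.

\emph{Verification of the estimates.} By \eqref{grad}, the left-hand side of \eqref{c1} is at most $C\sigma_0^{1/4}$. This is at most $\delta$ if $c_1$ is small.

By \eqref{cell},
$$(L-\omega_\xi^2M)U_\xi=D_\xi e_\xi+ihMU_\xi.$$
Together with \eqref{shell} and $\|U_\xi\|_\av^2\le2$, this gives \eqref{c2}.

Finally, let $\xi,\xi'\in\Xi$ differ only in the first coordinate. By \eqref{llow}, Lemma~\ref{Lcomp}, and \eqref{shell},
$$ck|\xi-\xi'|\le Ck\eta+C|\lambda_\xi-\lambda_{\xi'}|+Cc_1^{1/2}k|\xi-\xi'|.$$
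For small $c_1$ the last term is absorbed by the left-hand side. Since $|\lambda_\xi-\lambda_{\xi'}|\le Ck|\omega_\xi-\omega_{\xi'}|$, we obtain \eqref{c3}.

The constants in the bounds for $\#\Xi$ and $\omega_\xi$, and those in \eqref{c2} and \eqref{c3}, depend only on $d$ and $m_\pm$. We take for $C_*$ a number that serves in all of them.\qed

\begin{thebibliography}{99}
\bibitem{AH} O.~Ajanki, F.~Huveneers, \emph{Rigorous scaling law for the heat current in disordered harmonic chain}, Comm. Math. Phys. \textbf{301} (2011), 841--883.

\bibitem{BG} A.~Benoit, A.~Gloria, \emph{Long-time homogenization and asymptotic ballistic transport of classical waves}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019); arXiv:1701.08600.

\bibitem{BDH} A.~Black, R.~Drogin, F.~Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, arXiv:2506.06468.

\bibitem{BLR} F.~Bonetto, J.~L.~Lebowitz, L.~Rey-Bellet, \emph{Fourier's law: a challenge to theorists}, in: Mathematical Physics 2000, Imperial College Press, London, 2000, 128--150.

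\bibitem{BBLM} S.~Boucheron, O.~Bousquet, G.~Lugosi, P.~Massart, \emph{Moment inequalities for functions of independent random variables}, Ann. Probab. \textbf{33} (2005), 514--560.

\bibitem{CMS} C.~Cacciapuoti, A.~Maltsev, B.~Schlein, \emph{Bounds for the Stieltjes transform and the density of states of Wigner matrices}, Probab. Theory Related Fields \textbf{163} (2015), 1--59.

\bibitem{CL} A.~Casher, J.~L.~Lebowitz, \emph{Heat flow in regular and disordered harmonic chains}, J. Math. Phys. \textbf{12} (1971), 1701--1711.

\bibitem{C+} A.~Chaudhuri, A.~Kundu, D.~Roy, A.~Dhar, J.~L.~Lebowitz, H.~Spohn, \emph{Heat transport and phonon localization in mass-disordered harmonic crystals}, Phys. Rev. B \textbf{81} (2010), 064301.

\bibitem{Dh} A.~Dhar, \emph{Heat transport in low-dimensional systems}, Adv. Phys. \textbf{57} (2008), 457--537.

\bibitem{DGR} M.~Duerinckx, A.~Gloria, M.~Ruf, \emph{A spectral ansatz for the long-time homogenization of the wave equation}, arXiv:2303.07684.

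\bibitem{GO} A.~Gloria, F.~Otto, \emph{An optimal variance estimate in stochastic homogenization of discrete elliptic equations}, Ann. Probab. \textbf{39} (2011), 779--856.

\bibitem{LS} J.~Lukkarinen, H.~Spohn, \emph{Kinetic limit for wave propagation in a random medium}, Arch. Ration. Mech. Anal. \textbf{183} (2007), 93--162.

\bibitem{McD} C.~McDiarmid, \emph{On the method of bounded differences}, in: Surveys in Combinatorics, Cambridge Univ. Press, 1989, 148--188.

\bibitem{M} Yu.~Meshkova, \emph{Variations on the theme of the Trotter--Kato theorem for homogenization of periodic hyperbolic systems}, arXiv preprint, April 2019.

\bibitem{Na} H.~Nakazawa, \emph{On the lattice thermal conduction}, Progr. Theoret. Phys. Suppl. \textbf{45} (1970), 231--262.

\bibitem{RLL} Z.~Rieder, J.~L.~Lebowitz, E.~Lieb, \emph{Properties of a harmonic crystal in a stationary nonequilibrium state}, J. Math. Phys. \textbf{8} (1967), 1073--1078.

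\bibitem{RG} R.~J.~Rubin, W.~L.~Greer, \emph{Abnormal lattice thermal conductivity of a one-dimensional, harmonic, isotopically disordered crystal}, J. Math. Phys. \textbf{12} (1971), 1686--1701.

\bibitem{V} T.~Verheggen, \emph{Transmission coefficient and heat conduction of a harmonic chain with random masses: asymptotic estimates on products of random matrices}, Comm. Math. Phys. \textbf{68} (1979), 69--82.
\end{thebibliography}
\end{document}
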